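\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,dsfont,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hcl}{H^{\rm cl}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\title[Peierls distortion with quantum nuclei]{Peierls distortion in the Su--Schrieffer--Heeger model with quantum nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Su--Schrieffer--Heeger Hamiltonian of polyacetylene, in which both electrons and nuclei are quantum particles. For every stiffness of the chain, we prove that the ground state has long-range dimer order once the nuclear mass exceeds a threshold that does not depend on the length of the chain. We also prove that the chain has a charge gap and a spin gap, although its phonons are acoustic, and that a soliton costs a positive energy. The order persists with Hubbard and unscreened Coulomb interactions of any strength, provided the classical chain satisfies a dimerization condition. The proof uses no expansion. It rests on a local Born--Oppenheimer inequality, and on a dichotomy which locates a defect in an arbitrarily long chain at a small cost in energy.
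\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The bonds of polyacetylene are alternately short and long. The explanation goes back to Peierls~\cite{Pei}: at half filling, a distortion of period two opens a gap at the Fermi level, and the electrons gain more energy than the lattice loses. The standard model for this \textbf{Peierls distortion} is the electron--phonon Hamiltonian of Su, Schrieffer and Heeger (SSH)~\cite{SSH}. The existing proofs of dimerization in this model~\cite{KL,LN,GKS} assume infinitely heavy nuclei, whose positions minimize an energy. With a finite mass, the nuclei have a zero-point motion, and pairs of domain walls appear with positive density. In one dimension, such fluctuations can destroy the order~\cite{FH}.

In this paper, we prove that the distortion and the insulating gap survive for heavy nuclei of finite mass, uniformly in the length of the chain. We describe the classical model first, since our results are stated in terms of it.

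\subsection{The model with classical nuclei}
The atoms are labelled by $j\in\Z_L=\Z/L\Z$, with $L\ge4$. The bond $j$ joins the atoms $j$ and $j+1$, and carries a hopping amplitude $t_j\in\R$. On the fermionic Fock space, we set
\[
n_{j\sigma}=c^*_{j\sigma}c_{j\sigma},\qquad q_j=n_{j\uparrow}+n_{j\downarrow}-1,\qquad K_{j\sigma}=c^*_{j\sigma}c_{j+1,\sigma}+c^*_{j+1,\sigma}c_{j\sigma},
\]
and $N_\sigma=\sum_jn_{j\sigma}$. In the units of~\cite{GKS}, the Hamiltonian of the configuration $\bt=(t_j)$ is
\begin{equation}\label{eq:Hcl}
\boxed{\Hcl(\bt):=\frac\mu2\sum_j(t_j-1)^2-\sum_{j,\sigma}t_jK_{j\sigma}+\cV.}
\end{equation}
Here $\mu>0$ is the stiffness, and the interaction is
\[
\cV:=U\sum_j\left(n_{j\uparrow}-\tfrac12\right)\left(n_{j\downarrow}-\tfrac12\right)+\sum_{1\le i<j\le L}v(j-i)\,q_iq_j,\qquad v(r):=V\frac{\sin(\pi/L)}{\sin(\pi r/L)},
\]
with $U\in\R$ and $V\ge0$. The function $v$ is the Coulomb potential between the vertices of a regular polygon. The SSH model corresponds to $U=V=0$. As in~\cite{LN,GKS}, neither the number of electrons nor the total length of the ring is prescribed.

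For $L$ even, Kennedy and Lieb~\cite{KL} proved that the optimal $\bt$ is $2$-periodic when $\cV=0$. Lieb and Nachtergaele~\cite{LN} obtained $2$-periodic minimizers for interacting electrons, with the optimal boundary condition. Gontier, Kouande and S\'er\'e~\cite{GKS} added the electronic entropy and determined the critical temperature. Odd chains, which carry a kink or \emph{soliton}, are studied in~\cite{GS,GKS2}.

For $L$ even, let $g_L(a,b)$ be the lowest eigenvalue of $L^{-1}\Hcl(a,b,\dots,a,b)$, minimized over periodic and antiperiodic boundary conditions for each spin. It is continuous and symmetric in $(a,b)$. We set
\[
\gamma_L:=g_L-\min g_L.
\]
The \emph{classical minimizers} are the limits of sequences $(a_L,b_L)$ with $\gamma_L(a_L,b_L)\to0$, along any sequence of even $L\to\infty$. They form a nonempty compact set $\cM$, see~\eqref{eq:coercive}. We say that the classical chain is \textbf{dimerized} if all minimizers have a strong bond and a weak bond, in the following sense:
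\begin{equation}\label{D}\tag{D}
\text{there is $t_*\in\R$ such that $(a-t_*)(b-t_*)<0$ for all $(a,b)\in\cM$.}
\end{equation}
In this case we write $\delta:=\min_{\cM}|a-b|/2>0$. Condition~\eqref{D} holds whenever the minimizer is unique up to translation and is not $1$-periodic. The next lemma is proved in Appendix~\ref{app}. Its first item is the usual Peierls instability.

\begin{lemma}\label{lem:D}
Condition~\eqref{D} holds in each of the following cases.
\begin{enumerate}[i)]
\item $U=V=0$ and $\mu>0$ is arbitrary. Then $\cM=\{(W_0\pm\delta_0,W_0\mp\delta_0)\}$ with $W_0,\delta_0>0$.
\item $\mu>0$ is arbitrary and $|U|+V$ is small enough.
\item $U$ and $V$ are arbitrary and $\mu$ is small enough.
\end{enumerate}
\end{lemma}

\subsection{The model with quantum nuclei, main results}
Each nucleus now has a mass $M$, a displacement $u_j\in\R$ and a momentum $p_j=-i\partial_{u_j}$. The Hamiltonian acts on $L^2(\R^L)$ tensored with the Fock space, and is given by
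\begin{equation}\label{eq:H}
\boxed{H_L(W):=\sum_j\frac{p_j^2}{2M}+\Hcl(\bt),\qquad t_j=W+u_j-u_{j+1}.}
\end{equation}
The mean amplitude $W\in\R$ encodes the length of the ring. The ground state energy is
\[
E_L:=\inf_{W\in\R}\ \inf\operatorname{spec}H_L(W).
\]
Once the centre of mass is removed, $H_L(W)$ has compact resolvent and both infima are attained. A minimizing vector is called a \emph{ground state}. It is \emph{translation invariant} if it is an eigenvector of the shift $j\mapsto j+1$, and such ground states always exist. For $L$ even, the local distortion and its average over an arc $I\subset\Z_L$ are
\[
\Delta_j:=(-1)^j\,\frac{t_j-t_{j-1}}2,\qquad m_I:=\frac1{|I|}\sum_{j\in I}\Delta_j.
\]

Our first result is long-range order in the SSH model.

\begin{theorem}\label{th:SSH}
Let $U=V=0$, $\mu>0$ and $\eta>0$. There are $M_0$ and $L_0$ such that, for all $M\ge M_0$ and all even $L\ge L_0$, every translation invariant ground state satisfies
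\[
\left|\langle\Delta_i\Delta_j\rangle-\delta_0^2\right|\le\eta\qquad\text{for all }i,j\in\Z_L.
\]
\end{theorem}

The point is that $L\to\infty$ at fixed $M$. The total zero-point energy, of order $LM^{-1/2}$, is then much larger than the energy of a domain wall, so semiclassical analysis at fixed $L$ says nothing about distant bonds. Translation symmetry is also broken in the thermodynamic sense, see Remark~\ref{rem:field}.

Theorem~\ref{th:SSH} follows from an operator inequality which allows interactions, and which applies to every state of low energy. Both theorems are proved in Section~\ref{sec:order}.

\begin{theorem}\label{th:order}
Let $\mu>0$, $U\in\R$ and $V\ge0$ satisfy~\eqref{D}, and let $0\le r<\delta$. There are $C$ and $L_0$ such that, for all $M\ge1$, all even $L\ge L_0$, all $W\in\R$ and all disjoint arcs $I_1,\dots,I_n$ of at least two atoms,
\[
\sum_{i=1}^n\one\left(|m_{I_i}|\le r\right)\le C\left(H_L(W)-E_L+\frac n{\sqrt M}+\frac1L\right).
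\]
\end{theorem}

The constant does not depend on the lengths of the arcs. With $n=1$, we see that in any ground state the whole ring is dimerized with probability $1-O(M^{-1/2}+L^{-1})$. Next, cut the ring into blocks of any fixed length. In any sequence of states of energy $E_L+o(L)$, the expected fraction of blocks with $|m_I|\le r$ is asymptotically at most $CM^{-1/2}$.

Our last result states that the chain is an insulator. One does not expect a gap above the ground state, since sound waves have arbitrarily low energy. There is however a gap for all excitations carrying charge or spin.

\begin{theorem}\label{th:gap}
For every $\mu>0$, there are $c,\kappa_0,M_0,L_0>0$ such that the following holds for $|U|+V\le\kappa_0$, $M\ge M_0$ and $L\ge L_0$.
\begin{enumerate}[i)]
\item If $L$ is even, then $H_L(W)\ge E_L+c$ on the orthogonal complement of the spin singlets with $L$ electrons, for all $W$.
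\item If $L$ is odd and $V=0$, then $E_L\ge\frac12(E_{L-1}+E_{L+1})+c$.
\end{enumerate}
\end{theorem}

The second item says that the creation energy of the quantum soliton is positive. The proof is given in Section~\ref{sec:gap}.

\medskip

To our knowledge, dimerization had not been proved for~\eqref{eq:H} at any finite mass. Fradkin and Hirsch~\cite{FH} predicted, from renormalization group arguments and simulations, that the SSH chain with spin is dimerized for all couplings and all masses. We prove this for all couplings and $M\ge M_0(\mu)$. We do not treat light nuclei, and we do not prove~\eqref{D} beyond the cases of Lemma~\ref{lem:D}.

For quantum phonons, Freericks and Lieb~\cite{FL} proved that the ground state of a finite system is a singlet. Charge order is known for Holstein-type models in dimension at least two, by work of Macris and Piguet~\cite{MP} and Miyao~\cite{Miy}. Chiral order in the related Euclidean lattice Gross--Neveu models is obtained by Fabbri and Goller~\cite{FG}, and dimerization in some spin chains without phonons is proved in~\cite{ADW}. Yin and Lucas~\cite{YL} prove symmetry breaking in gapless quantum systems whose classical limit orders at positive temperature, which is not the situation of a single chain.

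Our proof has two steps. We first show that the classical cost of a defect \emph{at a given place} is a lower bound for $H_L-E_L$, up to the zero-point energy of a bounded number of atoms (Proposition~\ref{prop:local}). This builds on the reflection positivity of~\cite{LN,KLS} and on the doubling argument behind chessboard estimates~\cite{FILS}. A disordered arc must contain a defect, but at an unknown place, and we cannot afford a sum over its positions. In the second step we find it by dichotomy. Localizing an average over $\ell$ atoms costs an energy $O(1/(M\ell))$, which is summable over dyadic scales. For the gaps, the same dichotomy is applied to the electronic polarization.

\section{Proofs of long-range order}\label{sec:order}

Throughout the proofs, we write
\[
\eps:=\sqrt{\frac{\mu}{2M}},\qquad\kappa:=\frac{|U|}4+V,
\]
and we assume $M\ge1$. A superscript $0$ refers to the model with $U=V=0$. Operator inequalities are meant in the sense of forms. Our observables do not involve the centre of mass, so the inequalities remain true after its removal. Constants $C,c>0$ never depend on $L$ or $M$. We check in Appendix~\ref{app} that
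\begin{equation}\label{eq:compare}
\cV\ge-\kappa L,\qquad g_L^0-\kappa\le g_L\le g_L^0.
\end{equation}
Since $\|K_{j\sigma}\|=1$ and $g_L^0(1,1)\le0$, this gives
\begin{equation}\label{eq:coercive}
\gamma_L(a,b)\ge\frac\mu8(a^2+b^2)-C.
\end{equation}

\subsection{Partially clamped rings}
The reflection argument of~\cite{LN} requires the amplitudes of the cut bonds to be numbers. We therefore work with a larger family of Hamiltonians. For signs $\zeta_{j\sigma}=\pm1$, let $\Hcl(\bt,\zeta)$ be~\eqref{eq:Hcl} with $K_{j\sigma}$ replaced by $\zeta_{j\sigma}K_{j\sigma}$. Up to a gauge transformation, this is a choice of periodic or antiperiodic boundary condition for each spin. For a set $F\subset\Z_L$ of \emph{clamped} atoms and for $s\in\R^L$, we define
\[
H(F,s,\zeta):=\sum_{j\notin F}\frac{p_j^2}{2M}+\Hcl(\bt,\zeta),\qquad t_j=s_j+u_j-u_{j+1},\qquad u_j:=0\ \text{ for }j\in F.
\]
Given a real function $X$ of the occupation numbers, we set
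\[
E(F,s,X):=\min_\zeta\ \inf\operatorname{spec}\left(H(F,s,\zeta)-X\right),
\]
and we omit $X$ when it vanishes. The \emph{mirror image} $\overline X$ of $X$ is obtained by reflecting the atoms and replacing each $n_{j\sigma}$ by $1-n_{j\sigma}$.

\begin{lemma}\label{lem:moves}
Let $F\subset F'$.
\begin{enumerate}[i)]
\item \emph{(Clamping.)} $E(F,s,X)\ge\inf_{s'}E(F',s',X)$, where $s'$ agrees with $s$ on the bonds having both ends in $F$.
\item \emph{(Releasing.)} $E(F,s,X)\le E(F',s,X)+\eps|F'\setminus F|$.
\item \emph{(Reflecting.)} Suppose that two bonds, whose four ends are distinct and lie in $F$, cut the ring into arcs $\Lambda_\pm$, which have equal lengths if $V>0$. Suppose that $X=X_++X_-$, where $X_\pm$ only involves $\Lambda_\pm$. Then
\[
E(F,s,X)\ge\frac12\sum_\pm E\left(F_\pm,s_\pm,X_\pm+\overline{X_\pm}\right).
\]
Here $(F_\pm,s_\pm)$ describes the ring made of $\Lambda_\pm$ and its mirror image, with $s$ unchanged on the two cut bonds.
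\end{enumerate}
\end{lemma}

\begin{proof}
For i), we drop the kinetic energy of the atoms of $F'\setminus F$. What remains is a direct integral, over their displacements, of operators $H(F',s',\zeta)-X$.

For ii), we multiply a trial state by a centred Gaussian in $u_j$ of variance $y$, for each $j\in F'\setminus F$. The terms linear in $u_j$ have zero mean. Each atom thus adds $(8My)^{-1}+\mu y$ to the energy, and the minimum over $y$ is $\eps$.

For iii), we follow~\cite{LN,KLS}. The Jordan--Wigner transformation replaces the fermions by hard-core bosons $b_{j\sigma}$, which are real matrices. At fixed $(N_\uparrow,N_\downarrow)$ it only changes the signs on one bond, so it does not affect the minimum over $\zeta$. We then exchange $b$ and $b^*$ on $\Lambda_-$. Up to the elastic energy of the cut bonds, which is the same constant in the three rings, the operator becomes
\[
H_+\otimes1+1\otimes H_--\sum_\nu O_\nu^+\otimes O_\nu^-,
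\]
where $H_\pm$ are real and bounded from below, and $O^\pm_\nu$ are real and bounded. Indeed, a cut bond $j$ with ends $x\in\Lambda_+$ and $y\in\Lambda_-$ contributes
\[
-\zeta_{j\sigma}s_j\left(b_{x\sigma}\otimes b_{y\sigma}+b^*_{x\sigma}\otimes b^*_{y\sigma}\right),
\]
and we put $\sqrt{|s_j|}$ in each factor and the sign in the second one. If $V>0$, say $\Lambda_+=\{1,\dots,L/2\}$. The Coulomb coupling is $-\sum_{i,j\in\Lambda_+}v(i+j-1)\,q_i\otimes q_{1-j}$. The matrix $v(i+j-1)$ is positive semidefinite, because
\[
\frac1{\sin(\alpha+\alpha')}=\int_0^\infty\frac{e^{-z\tan\alpha}}{\cos\alpha}\,\frac{e^{-z\tan\alpha'}}{\cos\alpha'}\,\rd z,\qquad0<\alpha,\alpha'<\frac\pi2,
\]
and we put its square root in each factor.

It is enough to consider real trial states. Let $\psi=\sum_k\lambda_ke_k^+\otimes e_k^-$ be the Schmidt decomposition of such a state, and set $\psi_\pm:=\sum_k\lambda_ke_k^\pm\otimes e_k^\pm$. Both reduced density matrices of $\psi_\pm$ equal that of $\psi$ on $\Lambda_\pm$. In addition,
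\[
\langle O^+\otimes O^-\rangle_\psi=\sum_{k,l}\lambda_k\lambda_lO^+_{kl}O^-_{kl}\le\frac12\sum_\pm\sum_{k,l}\lambda_k\lambda_l(O^\pm_{kl})^2=\frac12\sum_\pm\langle O^\pm\otimes O^\pm\rangle_{\psi_\pm}.
\]
So the energy of $\psi$ is at least the mean of the ground state energies of the two operators $H_\pm\otimes1+1\otimes H_\pm-\sum_\nu O^\pm_\nu\otimes O^\pm_\nu$. We undo the particle--hole transformation on one factor, and change $u$ into $-u$ on the mirror arc. These operators then become those of the two reflected rings, for some signs $\zeta$.
\end{proof}

For $L$ even, our reference energy is $\tE_L:=\inf_sE(\emptyset,s)$.

\begin{lemma}\label{lem:ref}
For $L$ even, we have $E_L-C/L\le\tE_L\le L(\min g_L+\eps)$.
\end{lemma}

\begin{proof}
For the upper bound, we release all atoms of the best $2$-periodic clamped ring. For the lower bound, we use the twist of~\cite{LSM}. Let $\psi$ have energy at most $\tE_L+1/L$ for some $H(\emptyset,s,\zeta)$. After a translation in $u$, we may assume $s_j=W$ for all $j$. The upper bound and~\eqref{eq:compare} give $\sum_j\langle|t_j|\rangle_\psi\le CL$. Write $\prod_j\zeta_{j\sigma}=e^{i\theta_\sigma}$ with $\theta_\sigma\in\{0,\pi\}$. Then $H_L(W)$ is gauge equivalent to each of the two operators with hopping amplitudes $\zeta_{j\sigma}e^{\pm i\theta_\sigma/L}t_j$. Their mean has amplitudes $\zeta_{j\sigma}\cos(\theta_\sigma/L)t_j$. Hence $E_L\le\tE_L+1/L+\pi^2L^{-2}\sum_j\langle|t_j|\rangle_\psi$.
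\end{proof}

\subsection{A local Born--Oppenheimer inequality}

\begin{proposition}\label{prop:local}
For all even $L$, all $W$ and all $S\subset\Z_L$, we have
\begin{equation}\label{eq:local}
\boxed{H_L(W)\ge\tE_L+\sum_{j\in S}\big(\gamma_L(t_{j-1},t_j)-21\eps\big).}
\end{equation}
In the classical model, for all $\bt$ and $\zeta$,
\begin{equation}\label{eq:chess}
\Hcl(\bt,\zeta)\ge\sum_jg_L(t_{j-1},t_j).
\end{equation}
\end{proposition}

Inequality~\eqref{eq:chess} is the usual chessboard estimate. The useful feature of~\eqref{eq:local} is that the error is proportional to $|S|$ instead of $L$.

\begin{proof}
Fix $N>0$ and set $\widetilde\gamma:=\min(\gamma_L,N)-21\eps$. Let $\widehat S:=S+\{-1,0,1\}$, and define
\[
G(S,s):=E(\widehat S,s)-\sum_{j\in S}\widetilde\gamma(s_{j-1},s_j),\qquad G_*:=\inf_{S,s}G(S,s)>-\infty.
\]
It is enough to prove $G_*\ge\tE_L$. Indeed, \eqref{eq:local} then follows by dropping the kinetic energy of the atoms of $\widehat S$, and letting $N\to\infty$.

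\medskip
\underline{One reflection.} Take $(S,s)$ and two opposite bonds. We clamp their four ends, choosing $s'$ within $\eps/2$ of the infimum in Lemma~\ref{lem:moves}~i). The bonds adjacent to atoms of $S$ keep their values. We then reflect, and call $S_\pm$ the union of $S\cap\Lambda_\pm$ and of its mirror image. The clamped set of each reflected ring is the union of $\widehat{S_\pm}$ and of the four ends. Releasing at most four atoms in each ring, we obtain
\[
G(S_+,s_+)+G(S_-,s_-)\le2G(S,s)+9\eps.
\]
Both terms on the left are at least $G_*$, so
\begin{equation}\label{eq:double}
G(S_\pm,s_\pm)-G_*+9\eps\le2\left(G(S,s)-G_*+9\eps\right).
\end{equation}

\medskip
\underline{Iteration.} Assume that $G_*<\tE_L$, and choose $(S,s)$ with $G(S,s)<\min(\tE_L,G_*+\eps)$. By definition of $\tE_L$, the set $S$ contains some atom $j$. Let $(a,b)=(s_{j-1},s_j)$. We call \emph{run} an arc contained in $S$ whose adjacent bonds alternate between $a$ and $b$. Given a run of length $\ell$, we reflect in the bond at its end and keep the side of the run. This produces a run of length $\min(2\ell,L)$. After $k$ steps, with $L\le2^k<2L$, the run is the whole ring. By~\eqref{eq:double},
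\[
L\left(g_L(a,b)-\widetilde\gamma(a,b)\right)\le G_*+2^k\cdot10\eps\le G_*+20L\eps.
\]
The left-hand side is at least $L(\min g_L+21\eps)\ge\tE_L+20L\eps$, by Lemma~\ref{lem:ref}. This is a contradiction.

For~\eqref{eq:chess}, we apply the same iteration to $G(s):=E(\Z_L,s)-\sum_j\min(g_L(s_{j-1},s_j),N)$. No atom needs to be clamped or released, so each reflection at most doubles $G-\inf G$. Since $G\ge0$ on $2$-periodic configurations, a minimizing sequence shows that $\inf G\ge0$.
\end{proof}

\subsection{The dichotomy}\label{ssec:dich}
For $k\ge1$, a \emph{pair of order $k$} is a couple $P=(A,B)$ of consecutive intervals of $\Z$ with
\[
2^{k-1}\le|A|,|B|\le2^k,\qquad|A|+|B|\le L.
\]
Pairs are \emph{disjoint} if the sets $A\cup B$ are disjoint modulo $L$. Every arc with at least two elements is of the form $A\cup B$ for some pair. If $k\ge2$, we cut $A$ and $B$ into halves $A_1,A_2$ and $B_1,B_2$, as equal as possible. The \emph{children} of $P$ are the three pairs of order $k-1$
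\[
P^1=(A_1,A_2),\qquad P^2=(A_2,B_1),\qquad P^3=(B_1,B_2).
\]

Let $f$ be a real sequence, let $\bar f_A$ be its average over $A$, and let $Y\subset\R$ be closed. We denote by $[x,y]$ the segment between $x$ and $y$, in either order, and set
\[
d(P):=\dist\left(Y,[\bar f_A,\bar f_B]\right).
\]
The union of the three segments of the children is an interval, which contains $\bar f_A$ and $\bar f_B$. Therefore $\min_\alpha d(P^\alpha)\le d(P)$. For $\eta>0$, we select a nearly optimal child with the functions
\begin{equation}\label{eq:J}
J_\alpha:=\frac{\omega_\alpha}{(\sum_\beta\omega_\beta^2)^{1/2}},\qquad\omega_\alpha:=\Big(\eta+\min_\beta d(P^\beta)-d(P^\alpha)\Big)_+.
\end{equation}
The denominator is at least $\eta$. So $J=(J_\alpha)$ is a Lipschitz function of the four averages $\bar f_{A_1},\dots,\bar f_{B_2}$, with constant $C/\eta$. Moreover $d(P^\alpha)\le d(P)+\eta$ wherever $J_\alpha\ne0$. Hence, for all $r$,
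\begin{equation}\label{eq:select}
\sum_\alpha J_\alpha^2=1,\qquad\sum_\alpha J_\alpha^2\,\one\left(d(P^\alpha)\le r+\eta\right)\ge\one\left(d(P)\le r\right).
\end{equation}

\subsection{Proof of Theorem~\ref{th:order}: order at all scales}
We take $f=(\Delta_j)$ and $Y=\{0\}$, and fix $r'\in(r,\delta)$.

\medskip
\underline{The atomic scale.} We claim that there is $c_0>0$ such that, for $L$ large and even,
\begin{equation}\label{eq:barrier}
\dist\left(0,\left[\tfrac{b-a}2,\tfrac{b-a'}2\right]\right)\le r'\quad\Longrightarrow\quad\gamma_L(a,b)+\gamma_L(b,a')\ge c_0.
\end{equation}
Otherwise, by~\eqref{eq:coercive}, a sequence of counterexamples has a limit point which satisfies the left-hand condition, and for which $(a,b)$ and $(b,a')$ belong to $\cM$. By~\eqref{D}, $a$ and $a'$ lie on one side of $t_*$, and $b$ on the other. So $(b-a)/2$ and $(b-a')/2$ have the same sign, and modulus at least $\delta>r'$, a contradiction.

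Let $P=(A,B)$ be of order $1$. The segment $[m_A,m_B]$ is covered by the segments $[\Delta_j,\Delta_{j+1}]$ with $j,j+1\in A\cup B$. So~\eqref{eq:barrier} gives
\begin{equation}\label{eq:base}
\sum_{j\in A\cup B}\gamma_L(t_{j-1},t_j)\ge c_0\,\one\left(d(P)\le r'\right),\qquad|A\cup B|\le4.
\end{equation}

\medskip
\underline{The cost of one step.} Let $P$ be of order $k\ge2$. The linear part of the map $u\mapsto(\Delta_j)$ has norm at most $2$, so $|\nabla_um_I|^2\le4/|I|$ for every arc $I$. The functions~\eqref{eq:J} commute with $\Hcl(\bt)$. The IMS localization formula~\cite{CFKS} yields
\begin{equation}\label{eq:IMS}
\sum_\alpha J_\alpha H_L(W)J_\alpha=H_L(W)+\frac1{2M}\sum_\alpha|\nabla_uJ_\alpha|^2\le H_L(W)+\frac{C_0}{M2^k\eta^2},
\end{equation}
where $C_0$ is an absolute constant.

\medskip
\underline{Induction on the scale.} Let $\eta_k:=\frac14(r'-r)2^{-k/3}$, and define
\[
r_1:=r',\quad r_k:=r_{k-1}-\eta_k,\qquad e_1:=84\eps,\quad e_k:=e_{k-1}+\frac{C_0}{M2^k\eta_k^2}.
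\]
Both series are geometric. For all $k$, we have $r_k\ge r$ and $e_k\le84\eps+C/M\le CM^{-1/2}$. We claim that, for all disjoint pairs $P_1,\dots,P_n$ of orders $k_1,\dots,k_n$,
\begin{equation}\label{eq:induction}
H_L(W)\ge\tE_L+\sum_{i=1}^n\Big(c_0\,\one\left(d(P_i)\le r_{k_i}\right)-e_{k_i}\Big).
\end{equation}
We argue by induction on $\sum k_i$. If all orders equal $1$, the claim follows from~\eqref{eq:local} and~\eqref{eq:base}. Otherwise, say $k_1\ge2$, and let $J$ be associated with $P_1$ and $\eta=\eta_{k_1}$. We write~\eqref{eq:induction} with $P_1$ replaced by its child $P_1^\alpha$, multiply on both sides by $J_\alpha$, and sum over $\alpha$. All the indicator functions commute with $J_\alpha$. So~\eqref{eq:select} and~\eqref{eq:IMS} give~\eqref{eq:induction} for $P_1,\dots,P_n$.

Finally, we write $I_i=A_i\cup B_i$ with $P_i=(A_i,B_i)$ a pair. Since $m_{I_i}\in[m_{A_i},m_{B_i}]$, we have $d(P_i)\le|m_{I_i}|$. The theorem follows from~\eqref{eq:induction} and Lemma~\ref{lem:ref}.\qed

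\subsection{Proof of Theorem~\ref{th:SSH}: the two-point function}
Let $\psi$ be a translation invariant ground state, let $m:=m_{\Z_L}$ and let $\eta'>0$. Theorem~\ref{th:order} with $r$ close to $\delta_0$ shows that $\langle m^2\rangle\ge\delta_0^2-\eta'$ for $M$ and $L$ large. By Lemma~\ref{lem:D}~i) and~\eqref{eq:coercive}, there is $C=C(\eta')$ such that
\[
\tfrac14(a-b)^2\le\delta_0^2+\eta'+C\gamma_L(a,b)
\]
for all $(a,b)$ and all large $L$. Proposition~\ref{prop:local} with $S=\{j\}$ and Lemma~\ref{lem:ref} then give $\langle\Delta_j^2\rangle\le\delta_0^2+2\eta'$ for $M$ and $L$ large.

The shift maps $\Delta_j$ to $-\Delta_{j+1}$ and $m$ to $-m$. So $\langle\Delta_jm\rangle$ does not depend on $j$, and equals $\langle m^2\rangle$. It follows that
\[
\|(\Delta_j-m)\psi\|^2=\langle\Delta_j^2\rangle-\langle m^2\rangle\le3\eta'.
\]
Hence $\langle\Delta_i\Delta_j\rangle=\delta_0^2+O(\sqrt{\eta'})$, uniformly in $i$ and $j$.\qed

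\begin{remark}\label{rem:field}
Assume~\eqref{D}, let $0<r<r'<\delta$, and take $M$ and $L$ large, with $L$ even. Let $E_L(\xi)$ be the ground state energy in the presence of the staggered field $-\xi\sum_j(-1)^jt_j=-\xi Lm$. Let $f$ be a Lipschitz function equal to $0$ below $r$ and to $1$ above $r'$. For a translation invariant ground state $\psi$, Theorem~\ref{th:order} gives $\|f(\pm m)\psi\|^2\ge1/4$. The energy of $f(\pm m)\psi$ above $E_L$ is $(2M)^{-1}\langle|\nabla_uf(\pm m)|^2\rangle\le C/L$. Therefore
\[
E_L(\xi)\le E_L-r|\xi|L+C/L.
\]
So the energy per atom develops a corner at $\xi=0$ as $L\to\infty$.
\end{remark}

\section{Proofs of the gap estimates}\label{sec:gap}

In this section, constants depend only on $\mu$. When $L$ is odd, we assume $V=0$ and set $\tE_L:=\frac12(\tE_{L-1}+\tE_{L+1})$.

We attach to each bond $x\in\Z$ a \emph{height} $h_x\in\frac12\Z$, defined up to an additive constant in $\frac12\Z$ by
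\[
h_x-h_{x-1}=n_{x\uparrow}-\tfrac12,\qquad\text{so that}\qquad h_{x+L}=h_x+N_\uparrow-\tfrac L2.
\]
The average $\bar h_A$ is a local polarization, and $e^{2\pi i\bar h_A}$ is a local form of the twist operator of~\cite{LSM}. In a dimerized region, $\bar h_A$ is close to $\frac12\Z$. If $N_\uparrow\ne L/2$, it must cross the set $Y:=\frac14+\frac12\Z$ somewhere along the ring. We use Section~\ref{ssec:dich} with $f=h$ and this set $Y$, the pairs being now made of bonds. We also define
\[
X(P):=\sin^2(2\pi\bar h_A)+\sin^2(2\pi\bar h_B)+\chi(\bar h_A-\bar h_B),\qquad\chi(y):=\frac{y^2}{1+y^2}.
\]
Both $d(P)$ and $X(P)$ are independent of the additive constant. They only involve the set $Z(P)$ of the ends of the bonds of $P$. The mirror image of $X(P)$ is the function $X$ of the reflected pair. If $d(P)\le\frac18$, then $|\bar h_A-\bar h_B|\ge\frac1{16}$ or $\dist(\bar h_A,\frac12\Z)\ge\frac1{16}$. Thus
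\begin{equation}\label{eq:Xd}
c\,\one\left(d(P)\le\tfrac18\right)\le X(P)\le3.
\end{equation}
The induction will start at a large scale $R=2^{k_0}$, chosen at the end.

\subsection{Rigidity of the polarization in the classical chain}

\begin{lemma}\label{lem:rigid}
There is $\lambda>0$, independent of $R$, such that for $L$ large and even, all $\bt$ and $\zeta$, and all disjoint pairs $P_1,\dots,P_n$ of order $k_0$,
\[
\lambda\sum_{i=1}^nX(P_i)\le H^{{\rm cl},0}(\bt,\zeta)-L\min g_L^0+1+\frac nR.
\]
\end{lemma}

\begin{proof}
Let $T$ be the one-body hopping matrix of the up electrons, and $\rd\Gamma(T)$ its second quantization. We set $\widehat T:=\rd\Gamma(T)-\min\operatorname{spec}\rd\Gamma(T)\ge0$. By~\eqref{eq:chess},
\begin{equation}\label{eq:split}
H^{{\rm cl},0}(\bt,\zeta)-L\min g_L^0\ge\Xi+\widehat T,\qquad\Xi:=\sum_j\gamma_L^0(t_{j-1},t_j).
\end{equation}

\medskip
\underline{Removing the defects.} Let $a_0:=W_0+\delta_0$, $b_0:=W_0-\delta_0$ and $\rho:=(a_0-|b_0|)/4>0$. A bond is \emph{strong} if $|t_j-a_0|\le\rho$, and \emph{weak} if $|t_j-b_0|\le\rho$. An atom is \emph{good} if it has one bond of each type. By Lemma~\ref{lem:D}~i) and~\eqref{eq:coercive}, every other atom $j$ satisfies $1+|t_{j-1}|+|t_j|\le C\gamma_L^0(t_{j-1},t_j)$.

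Let $\Lambda$ be the set of the ends of the strong bonds having two good ends. An atom outside $\Lambda$ is at distance at most one from an atom which is not good. We delete all bonds having an end outside $\Lambda$. If $\Lambda=\Z_L$, we delete one weak bond. The resulting matrix $T'$ describes a union of open chains. The number of deleted bonds and the trace norm $\|T-T'\|_1$ are both at most $C(1+\Xi)$. Since $\|\rd\Gamma(\cdot)\|\le\|\cdot\|_1$, we get
\begin{equation}\label{eq:Tprime}
\widehat{T'}\le\widehat T+C(1+\Xi).
\end{equation}

On $\Lambda$, the strong bonds form a perfect matching and the weak bonds a partial matching. So $2\rho\le|T'|\le C$ on $\ell^2(\Lambda)$. The orthogonal matrix $\Sigma:=\operatorname{sgn}T'$ exchanges even and odd sites. It does not couple different chains, and on each chain $|\Sigma_{xy}|\le Ce^{-c|x-y|}$ by the Combes--Thomas estimate. Let $(e_x)$ be the canonical basis. The vectors $\varphi_x^\pm:=(1\pm\Sigma)e_x/\sqrt2$, for even $x\in\Lambda$, form orthonormal bases of the positive and negative spectral subspaces of $T'$. Therefore
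\begin{equation}\label{eq:nu}
\widehat{T'}\ge2\rho\sum_x\nu_x,\qquad\nu_x:=c^*(\varphi_x^+)c(\varphi_x^+)+c(\varphi_x^-)c^*(\varphi_x^-).
\end{equation}
We denote by $\langle\cdot\rangle_0$ the expectation in the Fermi sea of $T'$ on $\Lambda$, where all $\nu_x$ vanish.

We call a pair \emph{regular} if no deleted bond lies within distance $2R$ of it. The $P_i$ are disjoint and contain at least $R$ bonds each, so at most $C(1+\Xi)$ of them are not regular. By~\eqref{eq:Xd}, these contribute at most $C(1+\Xi)$. From now on, $P=(A,B)$ is regular, $Z:=Z(P)$, and $Z'$ is the $R$-neighbourhood of $Z$. The set $Z'$ lies in a single open chain.

\medskip
\underline{The polarization of the Fermi sea.} We normalize $h$ to vanish on the deleted bond at the left of this chain. Then $\bar h_A=\sum_yf(y)(n_{y\uparrow}-\frac12)$, where $y$ runs over the chain and $f(y):=|\{x\in A:x\ge y\}|/|A|$. Since $\Sigma_{yy}=0$, we have $\langle\bar h_A\rangle_0=0$. Positive and negative eigenvalues of $T'$ differ by at least $4\rho$, so, with Hilbert--Schmidt norms,
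\[
\langle\bar h_A^2\rangle_0=\left\|\one(T'>0)\,f\,\one(T'<0)\right\|_2^2\le\frac{\|[T',f]\|_2^2}{16\rho^2}\le\frac CR.
\]
The same holds for $B$. Hence $\langle X(P)\rangle_0\le C/R$.

\medskip
\underline{Localization.} We now normalize $h$ to vanish on the first bond of $A$. Each of $\bar h_A$, $\bar h_B$ and $\bar h_A-\bar h_B$ is then a constant plus $\rd\Gamma(f)$, for some $f$ supported in $Z$ with $|f|\le1$. Let $\Pi$ be the projection onto the span of the $\varphi_x^\pm$ with $x\in Z'$. For $y\in Z$, the vector $(1-\Pi)e_y$ vanishes if $y$ is even, and has squared norm $\sum_{x\notin Z'}\Sigma_{xy}^2$ if $y$ is odd. So $\|f-\Pi f\Pi\|_1\le CRe^{-cR}$.

Let $X'$ be obtained from $X(P)$ by replacing each $f$ by $\Pi f\Pi$. The functions $\sin^2$ and $\chi$ are operator Lipschitz, by the Duhamel and resolvent formulas. Hence $\|X(P)-X'\|\le C/R$, and $0\le X'\le3$. Let $Q$ be the projection onto the states with $\nu_x=0$ for all even $x\in Z'$. The operator $X'$ only involves the modes in the range of $\Pi$, and $Q$ fixes their state. So $QX'Q=\langle X'\rangle_0Q$, and
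\[
X'\le2QX'Q+2(1-Q)X'(1-Q)\le\frac CR+6\sum_{x\in Z'}\nu_x.
\]
The sets $Z'$ of the pairs $P_i$ have bounded overlap. Summing over $i$, and using~\eqref{eq:Tprime} and~\eqref{eq:nu}, we obtain $\sum_iX(P_i)\le C(\widehat T+\Xi+1+n/R)$. We conclude with~\eqref{eq:split}.
\end{proof}

\subsection{A local estimate in the quantum chain}

\begin{proposition}\label{prop:localX}
For $L$ large enough, depending on $\mu$ and $R$, and for every pair $P$ of order $k_0$,
\[
H_L(W)\ge\tE_L+\lambda X(P)-\tau,\qquad\tau:=\frac1R+CR\left(\eps+\kappa+\frac1L\right).
\]
\end{proposition}

\begin{proof}
Assume first that $L$ is even, and let $\ell:=|Z(P)|\le2R+1$. When $2^p\ell\le L$, we place copies of $P$ in $2^p$ consecutive arcs of $\ell$ atoms, each copy being the mirror image of the previous one. Let $X_p$ be the sum of their functions $X$, and set
\[
G_p:=\inf_sE(\emptyset,s,\lambda X_p)-\tE_L.
\]
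If $2^p\ell\le L/2$, we clamp the ends of the bond following the last arc and those of the opposite bond, then reflect and release. One of the reflected rings carries $X_{p+1}$, and the other carries nothing. So Lemma~\ref{lem:moves} gives
\[
G_p\ge\tfrac12G_{p+1}-4\eps.
\]
We stop when $L/2<2^p\ell\le L$. For this $p$, we drop the whole kinetic energy. By~\eqref{eq:compare} and Lemma~\ref{lem:ref}, we have $\cV\ge-\kappa L$ and $\tE_L\le L(\min g_L^0+\eps)$. Lemma~\ref{lem:rigid} then gives $G_p\ge-1-2^p/R-(\kappa+\eps)L$. It follows that
\[
G_0\ge\tfrac12G_1-4\eps\ge2^{-p}G_p-8\eps\ge-\frac1R-2\ell\left(\kappa+\eps+\frac1L\right)-8\eps,
\]
which is the result.

If $L$ is odd, we cut the ring into arcs of $(L\pm1)/2$ atoms, with $Z(P)$ at the end of the longer one. Lemma~\ref{lem:moves} gives again $G_0\ge\frac12G_1-4\eps$, where $G_1$ now refers to the ring of $L+1$ atoms. We conclude as before.
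\end{proof}

\subsection{Proof of Theorem~\ref{th:gap}: charge gap, spin gap and soliton energy}
We assume $\eps\le\frac18$, and set $\cK:=1+H_L(W)-\tE_L$.

\medskip
\underline{A bound on the hopping amplitudes.} We have $\inf_sE(\emptyset,s)\ge\tE_L-4\eps$, by definition if $L$ is even and by one reflection if $L$ is odd. In particular, $\cK\ge\frac12$. We clamp the ends of a bond $x$, replace its amplitude by $1$, and release them. This gives
\[
H_L(W)\ge\tE_L-6\eps+\frac\mu2(t_x-1)^2-2|t_x-1|,\qquad\text{hence}\qquad|t_x|\le C\cK.
\]

\medskip
\underline{The cost of one step.} Let $P$ be of order $k>k_0$. The functions~\eqref{eq:J} now depend on the occupation numbers $n=(n_{j\uparrow})$, and commute with everything except the hopping of the up electrons. Let $n^x$ be obtained from $n$ by exchanging the entries $x$ and $x+1$. Since $|J|=1$,
\[
\sum_\alpha J_\alpha\cK J_\alpha=\cK+\frac12\sum_xt_x\,|J(n)-J(n^x)|^2K_{x\uparrow}.
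\]
With a suitable choice of the additive constant, a jump across the bond $x$ changes $h_y$ by $\pm1$ for $y\equiv x \bmod L$, and leaves the other heights unchanged. So only the bonds of $P$ contribute. There are at most $2^{k+1}$ of them, and each satisfies $|J(n)-J(n^x)|\le C2^{-k}/\eta$. Using $|t_x|\le C\cK$, we find
\begin{equation}\label{eq:IMS2}
\sum_\alpha J_\alpha\cK J_\alpha\le\left(1+\frac C{2^k\eta^2}\right)\cK.
\end{equation}

\medskip
\underline{Induction on the scale.} Let $\eta_k:=\frac1{64}2^{-(k-k_0)/3}$, and define
\[
r_{k_0}:=\tfrac18,\quad r_k:=r_{k-1}-\eta_k,\qquad z_{k_0}:=1,\quad z_k:=\left(1+\frac C{2^k\eta_k^2}\right)z_{k-1}.
\]
Then $r_k\ge\frac1{16}$ and $z_k\le e^{C/R}$ for all $k$. There is $c_1>0$, independent of $R$, such that every pair $P$ of order $k\ge k_0$ satisfies
\begin{equation}\label{eq:induction2}
z_k\,\cK\ge1-\tau+c_1\one\left(d(P)\le r_k\right).
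\end{equation}
For $k=k_0$, this is Proposition~\ref{prop:localX} together with~\eqref{eq:Xd}. For $k>k_0$, we multiply the inequality for the child $P^\alpha$ by $J_\alpha$ on both sides, sum over $\alpha$, and use~\eqref{eq:select} and~\eqref{eq:IMS2}.

\medskip
\underline{The whole ring.} We write $\{1,\dots,L\}=A\cup B$, where $P^1:=(A,B)$ is a pair, and we set $P^2:=(B,A+L)$. If $N_\uparrow\ne L/2$, then $|\bar h_{A+L}-\bar h_A|\ge\frac12$. The union of the two segments is then an interval of length at least $\frac12$. It meets $Y$, so $\min_\alpha d(P^\alpha)=0$. We use~\eqref{eq:J} once more, with these two pairs and $\eta=\frac1{16}$. The proof of~\eqref{eq:IMS2} is unchanged, and~\eqref{eq:induction2} gives
\[
e^{C/R}\,\cK\ge1-\tau+c_1\one\left(N_\uparrow\ne L/2\right).
\]
We first choose $R$ large, and then $\eps$, $\kappa$ and $1/L$ small, so that $e^{-C/R}(1-\tau+c_1)\ge1+c_1/2$. We obtain
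\[
\boxed{H_L(W)\ge\tE_L+c_1/2\quad\text{on the subspace }N_\uparrow\ne L/2.}
\]
If $L$ is odd, this subspace is the whole space, and Lemma~\ref{lem:ref} gives ii). If $L$ is even, we use that $H_L(W)$ commutes with spin rotations. Every spin multiplet, other than a singlet with $L$ electrons, contains a vector with $N_\uparrow\ne L/2$. So Lemma~\ref{lem:ref} gives i).\qed

\appendix
\section{Dimerization of the classical chain}\label{app}

\begin{proof}[Proof of~\eqref{eq:compare}]
The function $v$ is convex on $\{1,\dots,L-1\}$. We extend it to $\Z_L$ by setting $v(0):=2v(1)-v(2)\in[0,2V]$. Its second differences $v''(r)$ are nonnegative for $r\ne0$, and their sum over $\Z_L$ vanishes. Hence
\[
(2-2\cos k)\,\widehat v(k)=\sum_rv''(r)(1-\cos kr)\ge0.
\]
As $\widehat v(0)\ge0$ too, $v$ is of positive type. So the Coulomb term is at least $-\frac12v(0)\sum_jq_j^2\ge-VL$. This proves that $\cV\ge-\kappa L$ and $g_L\ge g_L^0-\kappa$.

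For the upper bound, let $T_\sigma$ be the one-body hopping matrices. We use the quasi-free state with density matrices $\frac12(1-\operatorname{sgn}T_\sigma)$, where $\operatorname{sgn}0=0$. It minimizes the hopping energy. Since the ring is bipartite, $\langle n_{j\sigma}\rangle=\frac12$. By Wick's rule, the Hubbard term vanishes and $\langle q_iq_j\rangle\le0$ for $i\ne j$. So $g_L\le g_L^0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:D}]
The eigenvalues of the $2$-periodic hopping matrix are $\pm|a+be^{ik}|$, for $L/2$ equally spaced values of $k$. So $g_L^0$ converges locally uniformly to
\[
g^0(a,b):=\frac\mu4\left[(a-1)^2+(b-1)^2\right]-\frac1{2\pi}\int_0^{2\pi}|a+be^{ik}|\,\rd k.
\]
Since $g_L$ is a minimum over all signs, we have $g_L(a,b)=g_L(|a|,|b|)+\mu(a_-+b_-)$, where $a_-:=\max(-a,0)$. Together with~\eqref{eq:compare}, this shows that
\begin{equation}\label{eq:M}
\cM\subset\left\{(a,b)\in[0,\infty)^2:\ g^0(a,b)\le\min g^0+\kappa\right\}.
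\end{equation}

For $a+b\ge0$, we set $x=(a+b)^2/4$ and $y=(a-b)^2/4$. Then
\[
g^0=\frac\mu2\left(x-2\sqrt x+1+y\right)-\frac4\pi\int_0^{\pi/2}\sqrt{x\cos^2s+y\sin^2s}\,\rd s.
\]
This function is coercive and strictly convex on $[0,\infty)^2$. Its derivative in $x$ is $-\infty$ at $x=0$. Its derivative in $y$ is $-\infty$ at $y=0$, because $\sin^2s/\cos s$ is not integrable. So it has a unique minimizer $(W_0^2,\delta_0^2)$, with $W_0,\delta_0>0$. Since $\cM$ is symmetric and nonempty, \eqref{eq:M} proves i) and ii), with $t_*=W_0$.

For iii), we let $\mu\to0$. The functions $\mu g^0(\alpha/\mu,\beta/\mu)$ are uniformly coercive, and converge locally uniformly to
\[
\frac{\alpha^2+\beta^2}4-\frac1{2\pi}\int_0^{2\pi}|\alpha+\beta e^{ik}|\,\rd k\ \ge\ \frac{\alpha^2+\beta^2}4-\sqrt{\alpha^2+\beta^2}\ \ge\ -1.
\]
On $[0,\infty)^2$, the value $-1$ is attained exactly at $(2,0)$ and $(0,2)$. By~\eqref{eq:M}, the set $\mu\cM$ converges to these two points. So~\eqref{D} holds with $t_*=1/\mu$ for $\mu$ small enough.
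\end{proof}

\end{document}
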